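\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}

\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}

\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\vol}{vol}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\pr}{\mathbb{P}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\L}{\mathcal{L}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\scO}{\mathcal{O}}
\newcommand{\scE}{\mathcal{E}}
\newcommand{\scM}{\mathcal{M}}

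\title[K-polystable degenerations]{K-semistable manifolds without K-polystable degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A K-semistable polarised variety is expected to degenerate to a K-polystable one, as is the case for Fano varieties. We show that this fails for smooth varieties in every dimension at least three. We also show that the central fibre of an optimal degeneration need not admit an equivariant degeneration to a relatively K-polystable variety.
\end{abstract}

\maketitle

\section{Introduction}

K-stability was introduced to detect constant scalar curvature K\"ahler (cscK) metrics on a polarised variety $(X,L)$, and is modelled on Geometric Invariant Theory \cite{D02}. In that theory an unstable point has an optimal degeneration whose limit is relatively semistable, and a semistable point degenerates to a polystable one. The second statement is the analogue of the Jordan--H\"older theorem, and it is the reason that moduli spaces parametrise polystable objects. For Fano varieties with $L=-K_X$ it was proved by Li--Wang--Xu \cite{LWX}.

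For general polarisations, Dervan proved that the central fibre of an optimal degeneration is relatively K-semistable \cite{Der}. Here a test configuration is called optimal if it minimises the Donaldson--Futaki invariant divided by the $L^2$-norm. He placed this result at the start of a conjectural process, going back to Donaldson, which breaks any polarised variety into K-polystable pieces. The last step of the process is the expectation that what is K-semistable can be degenerated to something K-polystable. We show that this expectation is false, even for manifolds.

\begin{theorem}\label{main}
For every $n\geq 3$ there is a K-semistable smooth polarised variety $(X,L)$ of dimension $n$ with no K-polystable degeneration. That is, the central fibre of a normal test configuration for $(X,L)$ is never K-polystable.
\end{theorem}

The test configurations here may have any exponent and reducible central fibre, and they are not assumed to be compatible with the automorphisms of $X$. This gives the following statement about arbitrary families.

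\begin{corollary}\label{flat}
Let $(X,L)$ be as in Theorem \ref{main}. Let $(Y,H)$ be a reduced fibre of a flat polarised family over a smooth curve, whose other fibres are isomorphic to $(X,rL)$. If $\Aut(Y,H)$ is reductive, then $(Y,H)$ is not K-polystable.
\end{corollary}

Thus a moduli space whose points are K-polystable varieties with reductive automorphism group has no point representing a limit of $(X,L)$. The same phenomenon occurs for optimal degenerations, even when they exist and are smooth.

\begin{theorem}\label{optimal}
For every $n\geq 5$ there is a K-unstable polarised manifold of dimension $n$ with a non-product optimal degeneration, with smooth central fibre $(Y,H)$ and vector field $v$, such that the following holds. No test configuration for $(Y,H)$ which is equivariant for a maximal torus containing $v$ has a reduced central fibre which is K-polystable relative to $v$.
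\end{theorem}

The examples are explicit. In dimension three, $X$ is the blow-up of $Z\times\pr^1$ along $D\times\{0,\infty\}$, where $Z$ is a ruled surface over a curve of genus $71$ and $D\subset Z$ is a section. The $\C^*$-action on $X$ has moment interval $[-2,2]$. The numerical data are chosen so that cutting $X$ at \emph{any} rational level in $[-1,1]$ has Donaldson--Futaki invariant zero. One can therefore go on cutting forever. The work lies in proving that $X$ is K-semistable, and that no other degeneration avoids this problem.

For pairs the mechanism is known, the simplest case being $(\pr^1,0+\infty)$. Donaldson's parallelograms \cite{D02} and Sz\'ekelyhidi's trapezia \cite[Proposition 14]{Sz-toric} are semistable toric pieces which cannot be divided into finitely many stable ones; see also Odaka's work on log Calabi--Yau pairs \cite{Od}. Among manifolds, the closest examples we know are the two studied by Tian--Zhang \cite{TZ}. The first is J.~Liu's fivefold, which splits into two cscK pieces at a single irrational level. The second is a K-semistable toric surface whose Donaldson functional vanishes on a smooth non-affine convex function, and whose K-energy is unbounded below. Theorem \ref{main} differs in that it excludes a K-polystable central fibre for all normal test configurations, and the obstruction is not one of rationality.

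Our proof replaces a filtration by its initial filtrations under the $\C^*$-action, as in Codogni--Stoppa \cite{CS}, and applies Donaldson's estimate for Chow weights \cite{D05} to each weight space. To treat equality we adapt the blow-up argument of Stoppa \cite{St}, in the form given by Sz\'ekelyhidi and Boucksom \cite{Sz-filt}. We then compare the two opposite initial filtrations.

We do not treat surfaces, nor the limits in Corollary \ref{flat} with non-reductive automorphism group which do not arise from test configurations. We also leave open the question in \cite{Der} on the semistability of non-Noetherian optimal degenerations.

\section{K-stability}

We work over $\C$. A \emph{variety} is projective, reduced and equidimensional, but possibly reducible. A \emph{test configuration} of exponent $r$ for $(X,L)$ is a $\C^*$-equivariant flat family $(\X,\L)\to\C$, with $\L$ relatively ample and general fibre $(X,rL)$. It determines a decreasing, multiplicative, finitely generated $\Z$-filtration $F$ of $R=\bigoplus_k R_k$, where $R_k=H^0(X,kL)$ \cite{WN,BHJ}. Here and below $k$ runs through the multiples of a sufficiently divisible integer. The ring $\gr_F R$ is then the coordinate ring of the central fibre, and the weights of the $\C^*$-action are the jumping numbers of $F$. We write $\wt$ for the sum of the weights of a filtered vector space. With $n=\dim X$, set
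$$\dim R_k=a_0k^n+a_1k^{n-1}+O(k^{n-2}),\qquad \wt R_k=b_0k^{n+1}+b_1k^n+O(k^{n-1}).$$

\begin{definition}\cite{D02,St-note}
The \emph{Donaldson--Futaki invariant} is
$$\DF(\X,\L)=\frac{a_1}{a_0}b_0-b_1.$$
We call $(X,L)$ \emph{K-semistable} if this is always non-negative. It is \emph{K-polystable} if in addition every test configuration with $\DF=0$ is a product away from a subset of codimension two.
\end{definition}

All we use about K-polystability, beyond semistability, is that a test configuration with $\DF=0$ cannot increase the number of $n$-dimensional irreducible components. K-polystability relative to a vector field $v$ has the same consequence for $v$-equivariant test configurations orthogonal to $v$ \cite{Sz-rel}.

\begin{remark}\label{reduced}
Suppose that $(X,L)$ is smooth and K-semistable, and that a normal test configuration has K-semistable central fibre $Y$. Applying semistability to the induced action on $Y$ and to its inverse gives $\DF(\X,\L)=0$. Then $Y$ is reduced, since otherwise a normalised base change would have $\DF<0$ \cite[Section 7]{BHJ}.
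\end{remark}

Let $(Y,H)$ be a polarised variety with a $\C^*$-action, and let $A=\bigoplus A_{k,\lambda}$ be the weight decomposition of its coordinate ring. The \emph{limit measure} is the limit of $k^{-n}\sum_\lambda(\dim A_{k,\lambda})\delta_{\lambda/k}$. For $c\in\Q$, the \emph{cut at $c$} is the filtration giving $A_{k,\lambda}$ the weight $\min(\lambda,ck)$. Its Rees algebra is the part of $A[t^{\pm1}]$ with degrees in a rational polyhedral cone, so the cut is a test configuration.

\begin{lemma}\label{cut}
Suppose that the limit measure is non-zero and has no atoms on an open interval $J$, and that the cut at every rational $c\in J$ has $\DF=0$. Then $(Y,H)$ is not K-polystable.
\end{lemma}

\begin{proof}
On each component of $Y$ the numbers $\lambda/k$ are dense in an interval, and the limit measure is a sum of measures supported on these intervals. Hence some rational $c\in J$ is interior to one of them. The central fibre of the cut at $c$ is the union of the two schemes with coordinate rings $\bigoplus_{\lambda\leq ck}A_{k,\lambda}$ and $\bigoplus_{\lambda\geq ck}A_{k,\lambda}$, glued along the part with $\lambda=ck$. A component of $Y$ gives two $n$-dimensional components of this union if $c$ is interior to its interval, and one otherwise. So the number of components increases.
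\end{proof}

We next recall the concave transform \cite{LM,BC,WN}. Let $F$ be a multiplicative filtration of the section ring of an ample line bundle on a manifold, with weights $O(k)$ in degree $k$. We do not require finite generation. Let $\nu$ be a $\Z^n$-valued valuation given by leading exponents in local coordinates, and let $\Delta$ be the Okounkov body. The graded series $V^c=\bigoplus_k F^{\lceil ck\rceil}R_k$ has Okounkov body $\Delta(V^c)\subset\Delta$, and the \emph{concave transform} is
$$G(x)=\sup\{c: x\in\Delta(V^c)\}.$$
It has the following properties.
\begin{enumerate}[(i)]
\item $G$ is bounded, concave and upper semicontinuous. Hence it is continuous on every polytope contained in $\Delta$.
\item The weights on $R_k$ are indexed by the points $\alpha\in\nu(R_k\setminus 0)$, and satisfy $\lambda_\alpha\leq kG(\alpha/k)$.
\item The limit measure of the weights is the pushforward of Lebesgue measure by $G$.
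\item For $c<\max G$, the series $V^c$ contains an ample series, $\Delta(V^c)=\{G\geq c\}$, and $\vol V^c=n!\vol\{G\geq c\}$.
\end{enumerate}

\begin{theorem}[Boucksom {\cite[Theorem B]{Sz-filt}}]\label{boucksom}
Let $N$ be an ample line bundle on a projective manifold $Z$. Let $V$ be a graded subalgebra of its section ring which contains an ample series and has $\vol V<\vol N$. Then there are a point $o\in Z$ and $\epsilon>0$ such that, for all $k$, every element of $V_k$ vanishes to order at least $\epsilon k$ at $o$.
\end{theorem}

The last tool is a form of Donaldson's estimate for Chow weights.

\begin{lemma}\cite{D05}\label{chow}
Let $N$ be very ample on a manifold $Z$ of dimension $d$. Suppose $N$ has a Hermitian metric with positive curvature $\omega$, whose Bergman function is a constant times $1+O(\eta)$ in $C^2(\omega)$, with $\eta$ small. Consider a filtration of the section ring, with weights $\lambda_1,\dots,\lambda_h$ on $H^0(Z,N)$, whose limit measure has barycentre $\beta$. Then
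$$\frac1h\sum\lambda_i\leq\beta+O(\eta)\max|\lambda_i|.$$
\end{lemma}

\begin{proof}
Choose an $L^2$-orthonormal basis $s_i$ adapted to the filtration. The normalised Monge--Amp\`ere energy of $\log\sum e^{t\lambda_i}|s_i|^2$ is convex in $t$. Its slope at infinity is the barycentre for the filtration generated in degree one \cite{D05}, which is at most $\beta$. Its derivative at zero is $\sum\lambda_i\mu_i$, where
$$\mu_i=\frac1{N^d}\int_Z\frac{|s_i|^2}{\sum_l|s_l|^2}\,\omega_{FS}^d=\frac{1+O(\eta)}h.\qedhere$$
\end{proof}

\section{The example}

Fix $n\geq3$ and put $d=n-1$. Let $C$ be a curve of genus $71$, and $\scE$ a stable bundle on $C$ of rank two with trivial determinant. On $\pr(\scE)$ let $\xi=\scO(1)$ and let $f$ be a fibre. Thus $\xi$ is nef, $\xi^2=0$, $\xi\cdot f=1$, and the canonical class is numerically $-2\xi+140f$. Set
$$Z=\pr(\scE)\times C^{n-3},\qquad M=2\xi+380f+f_1+\dots+f_{n-3},$$
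where $f_i$ is the pullback of a point in the $i$th additional factor. Let $D\subset Z$ be the pullback of a smooth member of the very ample system $|\xi+361f|$. Since $\scE$ is stable, $Z$ has no non-zero holomorphic vector fields. By the Narasimhan--Seshadri theorem, $Z$ is a quotient by isometries of the product of $\pr^1$ with $d-1$ hyperbolic discs. In particular $c_1(M)$ contains a cscK metric.

For $y\in I=[-2,2]$ put
$$t=\max(|y|-1,0),\qquad L_y=M-tD,\qquad p=2-t,\qquad q=380-361t.$$
The class $L_y=p\xi+qf+\sum f_i$ is ample. We call $[-2,-1]$ and $[1,2]$ the \emph{ends} of $I$, and $[-1,1]$ the \emph{middle}. Define
$$w(y)=\frac{L_y^d}{d!}=pq,\qquad \kappa(y)=\frac{-K_Z\cdot L_y^{d-1}}{(d-1)!}=2q-140p-140(n-3)pq,$$
and
$$\sigma=\tfrac{12}{19}-140(n-3),\qquad \Theta(y)=19t^3(1-t).$$
The numbers are chosen so that
$$\kappa-\sigma w=480-582t-12(2-t)(20-19t)=114t-228t^2.$$
Since $w(\pm2)=19$, this gives
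\begin{equation}\label{ode}
\Theta''=\kappa-\sigma w,\qquad\Theta(\pm2)=0,\qquad\Theta'(\pm2)=\mp w(\pm2).
\end{equation}
This is the cscK equation of the Calabi ansatz. Its solution $\Theta$ is positive in the interior of the ends, and vanishes identically on the middle.

Let $X$ be the blow-up of $Z\times\pr^1$ along $D\times\{0,\infty\}$, with exceptional divisors $E_0,E_\infty$, and let
$$L=M+\scO_{\pr^1}(4)-E_0-E_\infty.$$
If $z$ is the coordinate on $\pr^1$, the weight decomposition for the natural $\C^*$-action is
$$R_k=H^0(X,kL)=\bigoplus_{|j|\leq2k}R_{k,j}z^j,\qquad R_{k,j}=H^0(Z,kL_{j/k})\subset H^0(Z,kM).$$
The case $[a,b]=I$ of the next lemma shows that $L$ is ample.

\begin{lemma}\label{slab}
Let $-2\leq a<b\leq2$ be real. There is a projective manifold $X'$ with $\C^*$-action, equivariantly birational to $X$, and an invariant ample $\R$-divisor $L'$ with
$$H^0(X',\lfloor kL'\rfloor)=\bigoplus_{ka\leq j\leq kb}R_{k,j}z^j.$$
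It contains disjoint divisors $Z_a,Z_b\cong Z$, on which $L'$ restricts to $L_a,L_b$. A section of weight $j$ vanishes along them to orders $j-ka$ and $kb-j$. The normal bundle of $Z_a$ is $\scO(-D)$ if $a<-1$, and that of $Z_b$ is $\scO(-D)$ if $b>1$.
\end{lemma}

\begin{proof}
If $[a,b]$ lies in an end, take $X'=\pr(\scO\oplus\scO(D))$ with its two natural sections. Otherwise blow up $Z\times\pr^1$ along $D\times\{0\}$ if $a<-1$, and along $D\times\{\infty\}$ if $b>1$. Let $Z_a,Z_b$ be the strict transforms of $Z\times\{0\},Z\times\{\infty\}$, and put $L'=M-aZ_a+bZ_b+E_0+E_\infty$, omitting any absent exceptional divisor.

Only ampleness needs an argument. Every curve degenerates under $\C^*$ to a sum of orbit closures and curves in the fixed locus. The fixed components are $Z_a$, $Z_b$ and copies of $D$, on which $L'$ restricts to the ample classes $L_a$, $L_b$ and $M|_D$. There are finitely many classes of orbit closures. Their degrees are $b-a$ and the lengths of the intervals into which $\pm1$ divide $[a,b]$. Kleiman's criterion now applies.
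\end{proof}

Let $u$ be a continuous function on $I$ which is concave on each end and on the middle. Define
$$\scM(u)=\int_{1<|y|<2}\Theta\,d(-u').$$
Then $\scM(u)\geq0$, with equality exactly when $u$ is affine on both ends. Write $h_{k,j}=\dim R_{k,j}$.

\begin{lemma}\label{sum}
We have $a_1/a_0=\sigma/2$, and for $u$ as above
$$\sum_jkh_{k,j}u(j/k)=\Big(k^{n+1}+\frac\sigma2k^n\Big)\int_Iuw\,dy-\frac{k^n}2\scM(u)+o(k^n).$$
\end{lemma}

\begin{proof}
By Riemann--Roch and vanishing, $h_{k,j}=w(j/k)k^d+\frac12\kappa(j/k)k^{d-1}+O(k^{d-2})$ uniformly in $j$. Since $uw$ is absolutely continuous, the Euler--Maclaurin formula and the Riemann--Lebesgue lemma show that the sum is
$$k^{n+1}\int_Iuw\,dy+\frac{k^n}2\Big(\int_Iu\kappa\,dy+(uw)(-2)+(uw)(2)\Big)+o(k^n).$$
Substitute \eqref{ode} and integrate by parts twice on each end. The boundary terms $\Theta u'$ vanish because $u$ is continuous and concave there. This proves the formula, and $u=1$ gives $a_1/a_0=\sigma/2$.
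\end{proof}

In particular the cut of $X$ at $c$ has $\DF=\Theta(c)/2$, which is zero for $|c|\leq1$.

\section{Proof}

Fix any test configuration $(\X,\L)$ for $(X,L)$, with filtration $F$. Taking the lowest term in $z$ of each section induces a filtration on every $R_{k,j}$, viewed as a subquotient of $R_k$. Taking the highest term induces another. We refer to these two choices by the signs $+$ and $-$. Both filtrations are multiplicative, and for both the weights on $R_k$ are the union of the weights on the $R_{k,j}$. For now we fix one sign.

Given a valuation $\nu$ on $Z$, we send a section with lowest (or highest) term $s_jz^j$ to $(j,\nu(s_j))$. This gives an Okounkov body $\Delta\subset I\times\R^d$ and a concave transform $G(y,x)$. For rational $y$, the filtered ring $\bigoplus_kR_{k,ky}$ has its own concave transform. By definition this is at most $G(y,\cdot)$. If $|y|<2$ the two agree in the interior of the slice, since the Okounkov cone of a semigroup commutes with slicing by a rational subspace meeting its interior \cite[Proposition A.1]{LM}.

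Unless otherwise stated, $\nu$ is given by the successive orders of vanishing along $f_1,\dots,f_{n-3}$, $f$ and a point of $f$. The slice of $\Delta$ over $y$ is then the box
$$\Delta_y=[0,1]^{n-3}\times[0,q]\times[0,p].$$
Indeed, the Okounkov body of $L_y$ lies in this box because $\xi$ is nef, and it has the same volume. Thus $\Delta$ is a polytope and $G$ is continuous. Write $\Delta_y=A_y[0,1]^d$ with $A_y$ diagonal, and let
$$e(y)=\int_{[0,1]^d}G(y,A_yx)\,dx$$
be the mean of $G$ on $\Delta_y$. On each end and on the middle, $A_y$ is affine in $y$, so $e$ is concave there. Put
$$\delta_{k,j}=kh_{k,j}e(j/k)-\wt R_{k,j}.$$

\begin{proposition}\label{semistable}
There is a constant $C_0$ with $\delta_{k,j}\geq-C_0k^{d-1}$, and
\begin{equation}\label{df}
\DF(\X,\L)=\frac12\scM(e)+\lim_{k\to\infty}k^{-n}\sum_j\delta_{k,j}.
\end{equation}
In particular $(X,L)$ is K-semistable.
\end{proposition}

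\begin{proof}
Give $kL_{j/k}$ its locally homogeneous metric. For large $k$ its Bergman kernel is the Poincar\'e series of the Bergman kernel on the universal cover of $Z$. The latter has constant norm on the diagonal. Relative to this constant, it is bounded by a product of terms $\cosh(\rho/2)^{-ck}$, where $\rho$ is the distance in a disc factor and $c>0$ is independent of $j$. Every non-trivial deck transformation moves points a definite distance in the disc factors. Hence the Bergman function of $Z$ is constant up to a relative error which is exponentially small in $k$, uniformly in $j$. By the Cauchy estimates the same holds in $C^2$.

The limit measure for the section ring of $kL_{j/k}$ has barycentre at most $ke(j/k)$. So Lemma \ref{chow}, with $\eta=k^{-2}$, gives the bound on $\delta_{k,j}$. By property (iii) we have $b_0=\int_\Delta G=\int_Iew\,dy$, and \eqref{df} follows from Lemma \ref{sum}. Both of its terms are non-negative.
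\end{proof}

\begin{proposition}\label{equality}
Suppose $\DF(\X,\L)=0$. Then $G(y,x)=g(y)$ for a continuous concave function $g$ on $I$ which is affine on both ends. Every weight $\lambda$ of $R_{k,j}$ satisfies $\lambda\leq kg(j/k)$, and
\begin{equation}\label{defect}
\sum_j\sum_\lambda\big(kg(j/k)-\lambda\big)=o(k^n).
\end{equation}
\end{proposition}

\begin{proof}
Both terms of \eqref{df} vanish. We first show that $G$ is constant on $\Delta_{y_0}$ for each rational $y_0\in(-1,1)$. Suppose not. Subtracting a real constant from $G$, and $k$ times that constant from the weights, does not change $\delta_{k,j}$. So for this step we may assume that $\min G(y_0,\cdot)=0$ and $e(y_0)=2\gamma>0$.

Let $\eta\in(0,\gamma)$ be small, depending only on $\gamma$ and $d$. The elements of $R_{k,ky_0}=H^0(Z,kM)$ of weight at least $\eta k$ form a series to which Theorem \ref{boucksom} applies. Let $o\in Z$ be the resulting point. Let $G'$ be the concave transform obtained when $\nu$ is the graded lexicographic valuation in coordinates at $o$.

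For small $\epsilon$, the corresponding Okounkov body $\Delta'$ of $M$ contains the simplex $\Sigma_\epsilon=\{x_i\geq0,\ \sum x_i\leq\epsilon\}$. The function $G'$ is continuous on $[-1,1]\times\Sigma_\epsilon$. For rational $y\in(-1,1)$, the functions $G'(y,\cdot)$ and $G(y,\cdot)$ have the same distribution, by (iii). Together with the choice of $o$, this gives $0\leq G'(y_0,0)\leq\eta$. Hence there is an open interval $J\ni y_0$ such that, for all small rational $\epsilon$,
$$|G'|\leq2\eta\text{ on }J\times\Sigma_\epsilon,\qquad e\geq\gamma\text{ on }J.$$

Take $y=j/k\in J$ with $k\epsilon\in\Z$, and let $U\subset R_{k,j}$ consist of the sections vanishing to order at least $k\epsilon$ at $o$. For large $k$ its codimension is
$$m_k=\binom{k\epsilon+d-1}{d}=\frac{\epsilon^d}{d!}k^d+\frac{\epsilon^{d-1}}{2(d-2)!}k^{d-1}+O(k^{d-2}).$$
We have $U=H^0(\mathrm{Bl}_oZ,k(M-\epsilon E))$, with $E$ the exceptional divisor. As $Z$ is cscK without holomorphic vector fields, the class $M-\epsilon E$ contains a cscK metric for small $\epsilon$ \cite{AP}. The Bergman function of this metric is a constant times $1+O(k^{-2})$ in $C^2$ \cite{Lu}. Lemma \ref{chow} therefore gives
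$$\wt U\leq k(h_{k,j}-m_k)\hat e(y)+O(k^{d-1}),$$
where $\hat e(y)$ is the mean of $G'(y,\cdot)$ on $\Delta'\setminus\Sigma_\epsilon$. By (ii), the remaining weights of $R_{k,j}$ have sum at most
$$k\sum_{|\alpha|<k\epsilon}G'(y,\alpha/k)\leq k^{d+1}\int_{\Sigma_\epsilon}G'(y,x)\,dx+C_d\,\eta\,\epsilon^{d-1}k^d,$$
with $C_d$ depending only on $d$. To see this, replace the sum by an integral one variable at a time. By concavity, $G'(y,\cdot)$ extended by zero outside $\Sigma_\epsilon$ has variation $O(\eta)$ on every line.

Now $we=(w-\epsilon^d/d!)\hat e+\int_{\Sigma_\epsilon}G'$, and in particular $\hat e=e+O(\epsilon^d)$. When we add the two estimates and subtract from $kh_{k,j}e(y)$, the terms of order $k^{d+1}$ cancel. We obtain
$$\delta_{k,j}\geq k^d\epsilon^{d-1}\Big(\frac\gamma{2(d-2)!}-C_d\eta-O(\epsilon)\Big)-O(k^{d-1}),$$
uniformly for $j/k\in J$. The bracket is positive when $\eta$ and then $\epsilon$ are small. So the limit in \eqref{df} is positive, a contradiction. By continuity, $G$ is constant on $\Delta_y$ for all $|y|\leq1$.

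Next consider the end $[1,2]$; the other is identical. Since $\scM(e)=0$, the average of the concave functions $y\mapsto G(y,A_yx)$ is affine on $[1,2]$. So each of them is affine. They agree at $y=1$, and we claim that their slopes agree. As $G$ is constant on $\Delta_1$, its supergradients at an interior point of this slice have the form $(\tau,0)$, and the set of such $\tau$ does not depend on the point. The one-sided derivative of $G$ in any direction $(1,\dot x)$ is the least such $\tau$. This proves the claim.

Thus $G=g(y)$ with $g=e$. The bound on the weights is (ii), and \eqref{defect} is the vanishing of the limit in \eqref{df}.
\end{proof}

We now have two functions $g_+$ and $g_-$, one for each sign. By (iii) they have the same distribution with respect to $w\,dy$. In particular they have the same minimum $\mu_0$ and the same maximum $\mu_1$. They would coincide if the test configuration were equivariant. The next result shows that they can only begin to differ in the middle.

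\begin{proposition}\label{dichotomy}
Suppose $\DF(\X,\L)=0$. Then either $g_+=g_-$, or there is $c_0<\mu_1$ with $\{g_+\geq c_0\}\subset[-1,1]$.
\end{proposition}

\begin{proof}
Assume $g_+\neq g_-$, so that $\mu_0<\mu_1$. For $\mu_0\leq c<\mu_1$ write
$$I_\pm(c)=\{g_\pm\geq c\}=[a_\pm(c),b_\pm(c)].$$
The functions $a_\pm$ and $-b_\pm$ are continuous, convex and non-decreasing. By (iv),
\begin{equation}\label{volume}
\vol V^c=n!\int_{I_+(c)}w\,dy=n!\int_{I_-(c)}w\,dy.
\end{equation}
Let $c_0<\mu_1$ be the largest number such that $I_+=I_-$ on $[\mu_0,c_0]$, and put $[a,b]=I_\pm(c_0)$. We must show that $[a,b]\subset[-1,1]$. Suppose that $a<-1$; the case $b>1$ is symmetric.

Let $(X',L')$ be given by Lemma \ref{slab}. Both the lowest and the highest exponent of an element of $V^{c_0}_k$ lie in $[ka,kb]$. So for $\theta\geq0$ we may regard $V^{c_0+\theta}$ as a graded series of $L'$.

Since $F$ is finitely generated, the asymptotic base divisors of the series $V^c$ live on a single birational model and are piecewise linear in $c$ \cite[Proposition 4.7]{ELMNP}. Thus there are a resolution $\pi:\tilde X\to X'$ and effective $\R$-divisors $\Gamma(\theta)$ on $\tilde X$, affine in $\theta$ for small $\theta\geq0$, with the following properties. All elements of $V_k^{c_0+\theta}$ vanish along $k\Gamma(\theta)$, the class $\pi^*L'-\Gamma(\theta)$ is nef, and
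$$\vol V^{c_0+\theta}=(\pi^*L'-\Gamma(\theta))^n.$$
Imposing vanishing of linear order at a point lowers the volume of an ample class. Since $\vol V^{c_0}=(L')^n$ by \eqref{volume}, it follows that $\Gamma(0)=0$. Write $\pi_*\Gamma(\theta)=\theta N$. Then
\begin{equation}\label{derivative}
\vol V^{c_0+\theta}=(L')^n-n\theta\,(L')^{n-1}\cdot N+O(\theta^2).
\end{equation}

Let $N_+$ and $N_-$ be the two limits of $N$ under the $\C^*$-action. They are effective and numerically equivalent to $N$. We label them so that the lowest terms of elements of $V_k^{c_0+\theta}$ vanish along $k\theta N_+$, and the highest terms along $k\theta N_-$. By \eqref{volume}, these terms span a series of full volume for the divisor
$$L'-\big(a_\pm(c_0+\theta)-a\big)Z_a-\big(b-b_\pm(c_0+\theta)\big)Z_b,$$
which is ample for small $\theta$. Such a series has no further vanishing of linear order. Hence
$$N_\pm=\alpha_\pm Z_a+\beta_\pm Z_b,\qquad\alpha_\pm\leq a_\pm',\qquad\beta_\pm\leq-b_\pm',$$
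where $a'_\pm,b'_\pm$ are the right derivatives at $c_0$. Comparing \eqref{volume} with \eqref{derivative} gives
$$w(a)a_\pm'-w(b)b_\pm'=w(a)\alpha_\pm+w(b)\beta_\pm.$$
Therefore $\alpha_\pm=a_\pm'$.

Restrict the relation $N_+\equiv N_-$ to $Z_a$. This divisor is disjoint from $Z_b$ and has normal bundle $\scO(-D)$, so $\alpha_+=\alpha_-$. Thus $a_+'=a_-'$. As $g_\pm$ are affine on $[-2,-1]$ and $a<-1$, both $a_+$ and $a_-$ are affine just to the right of $c_0$, so they agree there. By \eqref{volume}, so do $b_+$ and $b_-$. This contradicts the choice of $c_0$.
\end{proof}

We can now prove the results stated in the Introduction.

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{semistable}, $(X,L)$ is K-semistable. Suppose that a normal test configuration has K-polystable central fibre $(Y,H)$. By Remark \ref{reduced} it has $\DF=0$ and $Y$ is reduced. We consider the two cases of Proposition \ref{dichotomy}.

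Suppose first that $\{g_+\geq c_0\}\subset[-1,1]$ with $c_0<\mu_1$. We cut $Y$ using the action induced by the test configuration. Its limit measure is the pushforward of $w\,dy$ by $g_+$. As $g_+$ is concave, this is non-zero and has no atoms on $J=(c_0,\mu_1)$. For rational $c\in J$, put $u=\min(g_+,c)$. The terms of \eqref{defect} are non-negative, so the total weight of the cut at $c$ is
$$\sum_j\sum_\lambda\min(\lambda,ck)=\sum_jkh_{k,j}u(j/k)+o(k^n).$$
On the ends $u=g_+$ is affine, so $\scM(u)=0$. By Lemma \ref{sum} the cut has $\DF=0$. This contradicts Lemma \ref{cut}.

Suppose next that $g_+=g_-=g$. Define a multiplicative filtration by
$$F_g^\lambda R_k=\bigoplus_{kg(j/k)\geq\lambda}R_{k,j}z^j.$$
The lowest and highest exponents of an element of $F^\lambda R_k$ both satisfy $kg(j/k)\geq\lambda$. By concavity so do all exponents in between, and hence $F^\lambda\subset F_g^\lambda$. We obtain a ring homomorphism $\gr_FR\to\gr_{F_g}R$. By \eqref{defect}, its kernel in degree $k$ has dimension at most
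$$\sum_\lambda\dim\big(F_g^\lambda R_k/F^\lambda R_k\big)=o(k^n).$$
Since $Y$ is reduced of pure dimension $n$, a non-zero homogeneous ideal of its coordinate ring grows like $k^n$. So the kernel is zero, which means that $F=F_g$.

Thus the $\C^*$-action on $X$ induces one on $Y$, with weight spaces of dimension $h_{k,j}$ and limit measure $w\,dy$. By Lemma \ref{sum} with $u=\min(y,c)$, the cut for this action at every rational $c\in(-1,1)$ has $\DF=0$. This again contradicts Lemma \ref{cut}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{flat}]
Embed the family, near the given fibre, by a large power of the polarisation. The Hilbert point of $Y$ then lies in the orbit closure of that of $X$, and has reductive stabiliser. By Luna's slice theorem and the Hilbert--Mumford criterion, $Y$ is the central fibre of a test configuration for $(X,L)$ \cite[Proposition 1]{D12}. This test configuration is normal, because $X$ is normal and $Y$ is reduced. Now apply Theorem \ref{main}.
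\end{proof}

\begin{proof}[Proof of Theorem \ref{optimal}]
On a curve of genus two, let $P$ be the line bundle of a point and choose a non-split extension $0\to P\to\scE'\to\scO\to0$. Scaling the extension class gives a smooth test configuration $\mathcal W$ for $W=\pr(\scE')$, with central fibre $W_0=\pr(P\oplus\scO)$. Choose a polarisation with small fibres. Then $\DF(\mathcal W)<0$ \cite{RT}, and $W_0$ has an extremal metric whose extremal field is proportional to the generator $v$ of the action \cite{TF}.

Donaldson's inequality \cite{D05} states that $-\DF/\|\cdot\|_2\leq\|S(\omega)-\hat S\|_2$ for all test configurations and all K\"ahler metrics $\omega$ in the class, where $S(\omega)$ is the suitably normalised scalar curvature and $\hat S$ its average. For $\mathcal W$, the left hand side equals the right hand side evaluated at the extremal metric on $W_0$. This value is approached by metrics on the nearby fibres, which are copies of $W$.

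Let $X$ be our example of dimension $n-2$. Being K-semistable, it has metrics with $\|S(\omega)-\hat S\|_2$ arbitrarily small \cite[Corollary 1.3]{LW}. Using product metrics, we see that Donaldson's inequality is sharp for the test configuration $X\times\mathcal W$ for $X\times W$. So this is an optimal degeneration, with central fibre $Y=X\times W_0$.

Let $Y'$ be a reduced equivariant degeneration of $Y$ as in the statement. After conjugating, the torus contains the $\C^*$-action on $X$ as well as $v$. Its characters on the coordinate rings of $Y$ and $Y'$ agree, and are products of those of $X$ and $W_0$. Hence the cut of $Y'$ by the first action at any rational $c\in(-1,1)$ has $\DF=0$, by Lemma \ref{sum}, and is orthogonal to $v$. As in Lemma \ref{cut}, one of these cuts increases the number of components. So $Y'$ is not K-polystable relative to $v$.
\end{proof}

\end{document}
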